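# Higher Eigenvalues, Tree Rounding, and Polynomial-Time Approximation of Minimum Bisection

Claude

*Autonomous unpublished manuscript*

**Abstract**

Suppose the normalized Laplacian of a graph has at most $r$ eigenvalues below $\lambda\le 1$. Guruswami and Sinop approximate Minimum Bisection on such a graph within $(1+\varepsilon)/\lambda$, in time exponential in $r$ and with an imbalance of about $\sqrt n$ vertices. We give a randomized algorithm that runs in polynomial time for every $r$, returns an exactly balanced cut, and has approximation ratio
$$\frac{1+\varepsilon}{\lambda}+O_\varepsilon(\log r\,\log\log r).$$
The ratio is $(1+o(1))/\lambda$ when $\lambda\log r\log\log r\to0$. It is $O(\log r)$ when $\lambda\ge\log\log r/\log r$, which at $r=n$ recovers Räcke's bound for general graphs. The result extends to Small-Set Expansion and to partitions into a fixed number of parts.

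The algorithm rounds a semidefinite program of polynomial size to a tree. Its analysis uses a decomposition of the graph into fractional parts whose small sets expand at a logarithmic rate.

## 1 Introduction

Minimum Bisection asks for a split of a graph into equal halves that cuts as few edges as possible. For general graphs, the best published ratio we know of is Räcke's $O(\log n)$ [Räc08]. Guruswami and Sinop [GS11] obtained a ratio governed by the spectrum instead. If the normalized Laplacian has at most $r$ eigenvalues below $\lambda\le1$, then $O(r/\varepsilon^2)$ rounds of the Lasserre hierarchy give the ratio $(1+\varepsilon)/\lambda$.

That guarantee has two costs. The running time is $n^{O(r/\varepsilon^2)}$, later reduced to $2^{O_\varepsilon(r)}n^{O_\varepsilon(1)}$ [GS12], so polynomial time reaches only $r=O(\log n)$. Also, the two sides of the cut may differ by about $\sqrt n$ vertices. We remove both costs and pay an *additive* term that is nearly logarithmic in $r$.

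**Perspective.** The bounds of [GS11] and [Räc08] lie at the two ends $r=O(1)$ and $(r,\lambda)=(n,1)$. Their natural common generalization is a polynomial-time ratio of $(1+\varepsilon)/\lambda+O_\varepsilon(\log r)$. We fall short of this by a factor $\log\log r$ in the second term. The loss affects the order of the ratio only when $\lambda$ is within a factor $\log\log r$ of $1/\log r$, and we do not know how to remove it. When the additive term dominates, the exponential-time algorithms still have the better ratio.

### 1.1 Summary of results

Graphs have nonnegative edge weights and no isolated vertices. We write $\Gamma(U)$ for the weight of the edges leaving $U$. An instance also specifies integer vertex sizes $a_u\ge0$ in unary, with maximum $a_{\max}\ge1$, disjoint vertex sets $F_0,F_1$, and a target $\mu$. We assume it is feasible and put
$$\mathrm{OPT}=\min\{\Gamma(U):\ F_1\subseteq U\subseteq V\setminus F_0,\ a(U)=\mu\}.$$
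Call $U$ *admissible* if $F_1\subseteq U\subseteq V\setminus F_0$ and $\mu-a_{\max}<a(U)\le\mu$.

**Theorem 1.** *Let $0<\lambda\le1$, and suppose the normalized Laplacian has at most $r$ eigenvalues smaller than $\lambda$. Put $\kappa=\ln(4r/\lambda)$. There is a randomized polynomial-time algorithm that with high probability finds an admissible $U$ with*
$$\Gamma(U)\le\left(\frac1\lambda+O\Big(\kappa+\sqrt{\kappa\ln(\kappa/\lambda)/\lambda}\Big)\right)\mathrm{OPT}.\tag{1}$$
*The polynomial does not depend on $r$ or $\lambda$.*

To simplify (1), assume $r\ge16$. The error term is $O(\log r+\sqrt{\log r\log\log r/\lambda})$ if $1/\lambda\le\ln^3r$, and $O(\lambda^{-3/4})$ otherwise. This gives the three bounds in the abstract. It also shows that the ratio is always $O(\sqrt{\log\log r})\cdot(1/\lambda+\log r)$.

We obtain the ratio (1) for the following problems.

- MINIMUM BISECTION, with any prescribed cardinality $\mu$. Take $a_u=1$. The output has exactly $\mu$ vertices, compared with $\mu\pm O_\varepsilon(\sqrt\mu)$ in [GS11].
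- SMALL-SET EXPANSION in unweighted graphs. Take $a_u$ to be the degree. The volume error is below $d_{\max}$, compared with $O_\varepsilon(\sqrt{d_{\max}\mu})$.
- MINIMUM $k$-WAY SECTION for fixed $k$, with exact part sizes (Corollary 15).

**Remark 1** (An example). Let $n=2^m$, and suppose the eigenvalues grow at least as fast as those of the hypercube. Then at most $m^j$ of them lie below $2j/m$. Taking $j\approx\sqrt m/\ln m$ gives the ratio $O(\sqrt{\log n}\,\log\log n)$. In polynomial time, [GS11, GS12, Räc08] guarantee only $O(\log n)$ for such graphs.

**Remark 2** (Both terms are needed). The Small-Set Expansion Hypothesis [RS10] says that for every $\xi>0$ it is NP-hard to tell whether a regular graph has a set of a given size with expansion at most $\xi$, or all such sets have expansion at least $1-\xi$. Mix this graph with the complete graph in proportions $1-\lambda$ and $\lambda$. The mixture has $r=1$, and the two cases become $\lambda+\xi$ and $1-\xi$. So, under the hypothesis, the coefficient $1$ of $1/\lambda$ in (1) is optimal. Taking $(r,\lambda)=(n,1)$ shows that the additive term must grow with $r$.

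**Remark 3** (General PSD objectives). Theorem 1 cannot extend to all the positive semidefinite objectives of [GS11] unless NP $\subseteq$ BPP. Deciding whether $(\sum_u a_ux_u)^2$ vanishes somewhere on $\{\pm1\}^n$ is the Partition problem.

### 1.2 Techniques

Let $B\approx\mathrm{OPT}$, and take a metric of negative type in which the edges have total length at most $B$. We find $O(r)$ centers such that the distances $\rho_u$ to the nearest center satisfy $\sum_ud_u\rho_u=O(B\log r/\lambda)$. Building a tree on the centers costs $O(B\log r)$. Attaching the vertices to it one by one would cost $\sum_ud_u\rho_u$, which is the *product* of the two terms we want to add.

We therefore group the vertices into pieces. An optimal cut may take a fraction of each of many small pieces. We take whole pieces of the same total size instead, so that only one piece has to be split. Vertices in large pieces are still handled one by one, but a spectral argument bounds their cost by about $B/\lambda$.

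Gaussian rounding shrinks a set by a factor $e^{j}$ at a price proportional to $\sqrt j$. Using $j\approx\log r$ everywhere would be too expensive. We show that most vertices already lie in a small set, recognizable from the relaxation, so that a much smaller $j$ suffices. These sets come from an entropy bound on the optimal cut, which we obtain from the fractional decomposition.

### 1.3 Related work

Two earlier papers use higher eigenvalues in polynomial time and are the closest to ours. Kwok, Lau, Lee, Oveis Gharan and Trevisan [KLL+13] get the ratio $O(r/\lambda)$ for bisection, with sides between $n/5$ and $4n/5$. Oveis Gharan and Trevisan [OT13] approximate uniform sparsest cut within $O(\sqrt{\log r})$ when $\lambda$ exceeds the optimum by a factor of order $\log^{2.5}r$. They cover most of an SDP solution by $O(r)$ balls. Our Lemma 6(b) is an all-scales version of their structure theorem, with $\log r$ in place of $\log^2r$. The recent algorithm of [AHRS25] gives additive approximations and remains exponential in $r$.

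We use several known ideas.

- The passage from metric embeddings to trees for cuts is Räcke's [Räc08]. Our trees follow [CKR04, FRT04] and the version for terminals in [EGK+14].
- Small pieces are used to restore balance in [GMR+11]. The Gaussian partition is of the kind used in [CMM06].
- Tensoring, and the comparison of local with global correlation, appear in [AKK+08, BRS11].
- Section 6 adapts the potential argument of expander decomposition [KVV04]. Its search for small non-expanding functions is in the spirit of [ABS10], and uses a relaxation like that of [RST10] together with De Giorgi's level-set iteration. Fractional partitions are used for functional inequalities in [Che24].

### 1.4 Organization

Section 2 fixes notation, and Section 3 finds the centers. Section 4 gives the relaxation and derives Theorem 1 from two technical theorems. These are proved in Sections 5 and 6. Section 7 treats $k$ parts.

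## 2 Preliminaries

We work in the customary idealized model in which eigenvectors, optimal solutions of explicit convex programs, and Gaussian samples are exact. Metrics may vanish on distinct points.

### 2.1 Normalizing the instance

If $\lambda<1/n$, replace $(r,\lambda)$ by $(n,1)$. The resulting ratio $O(\log n)$ is within (1). So assume $\lambda\ge1/n$ and $r\le n$.

The case $\mathrm{OPT}=0$ is a subset-sum problem on the connected components. Otherwise we try a geometric sequence of budgets $B$, stop each run at its polynomial time bound, and keep the best admissible set. It suffices to analyze a run with $\mathrm{OPT}\le B\le(1+\lambda)\mathrm{OPT}$. Let $x\in\{0,1\}^V$ be the indicator of an optimal set.

Contract all edges of weight greater than $B$; none of them is cut by $x$. A new vertex inherits the total size and the constraints of its members. Its *measure* $d_u$ is the smaller of their total original degree and $n^2B$. Write $\mathrm{Vol}(W)=\sum_{u\in W}d_u$. Then
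$$d_u\ge\sum_vw_{uv},\qquad \mathrm{Vol}(V)\le n^3B,\qquad d_u>B\ \text{ if $u$ has several members}.\tag{2}$$
The symbols $n$ and $a_{\max}$ keep their original values.

For a scalar or vector valued function $f$, put
$$\|f\|_d^2=\sum_ud_u\|f_u\|^2,\qquad \mathcal E(f)=\sum_{\{u,v\}}w_{uv}\|f_u-f_v\|^2,\qquad(\Delta f)_u=\frac1{d_u}\sum_vw_{uv}(f_u-f_v).$$
We have only restricted to a subspace and decreased the measure. By Courant–Fischer, $\Delta$ still has at most $r$ eigenvalues below $\lambda$.

Fix a large absolute constant $C_0$, and set
$$K=\lceil C_0\ln(2r/\lambda)\rceil,\qquad\eta=\min\{1/10,\sqrt{K\lambda}\}.$$
Thus $K=\Theta(\kappa)$ and $256r<e^K\le n^{O(1)}$.

### 2.2 The low eigenspace

Let $\varphi_i$ be orthonormal eigenfunctions of $\Delta$ for the eigenvalues $\lambda_i<\lambda$. Let $P$ be the projection onto their span, applied coordinatewise. Then
$$\|f-Pf\|_d^2\le\mathcal E(f)/\lambda.\tag{3}$$
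Put $\tau_u=d_u\sum_i\varphi_i(u)^2$. The span contains the constants, so $\tau_u>0$ and $1\le\tau(V)\le r$.

**Lemma 2.**

*(a) If $\tau(Q)\le1/16$, then $\|f1_Q\|_d^2\le\frac18\|f\|_d^2+\frac2\lambda\mathcal E(f)$.*

*(b) If $Y_u=y_uz_u$ with $y_u\ge0$ and unit vectors $z_u$, then $\|PY\|_d^2\le\sum_ud_uy_u^2\sum_{v:\,y_v>0}\tau_v|\langle z_u,z_v\rangle|$.*

*(c) For every $Y$, $\ \|PY\|_d^4\le r\sum_{u,v}d_ud_v\langle Y_u,Y_v\rangle^2$.*

*Proof.* Cauchy–Schwarz gives $\|1_QPf\|_d^2\le\tau(Q)\|f\|_d^2$. Together with (3), this proves (a).

The numbers $p_{uv}=\sqrt{d_ud_v}\sum_i\varphi_i(u)\varphi_i(v)$ form a projection matrix with diagonal $\tau$, and $\|PY\|_d^2=\sum_{u,v}p_{uv}\sqrt{d_ud_v}\langle Y_u,Y_v\rangle$. For (b), use $|p_{uv}|\le\sqrt{\tau_u\tau_v}$ to get
$$|p_{uv}|\sqrt{d_ud_v}\,y_uy_v\le\tfrac12(d_uy_u^2\tau_v+d_vy_v^2\tau_u).$$
For (c), use Cauchy–Schwarz and $\sum p_{uv}^2\le r$. □

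### 2.3 Two random partitions

Both lemmas below are standard, and we include their short proofs.

**Lemma 3.** *Let $g_1,\dots,g_N\ge0$ be 1-Lipschitz for a metric $\delta$. Order the indices uniformly at random. Let $\mathrm{first}(u,t)$ be the first $i$ with $g_i(u)\le t$, or $\bot$ if there is none.*

*(a) $\int_0^\infty\Pr[\mathrm{first}(u,t)\ne\mathrm{first}(v,t)]\,dt\le(1+\ln N)\,\delta(u,v)$.*

*(b) If $\rho$ is 1-Lipschitz and $\rho_u\ge\rho_v>0$, then*
$$\int_0^2\Pr[\mathrm{first}(u,t\rho_u)\ne\mathrm{first}(v,t\rho_v)]\,dt\le6(1+\ln N)\,\delta(u,v)/\rho_u.$$

*Proof.* Sort the indices by the least $t$ at which they qualify at $u$ or at $v$. If the outputs differ, then the first index in the random order that qualifies at either point qualifies at just one. For the $k$th sorted index to play this role, it must precede the $k-1$ earlier ones in the random order. This has probability $1/k$.

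It remains to bound the measure of the $t$ for which a given index $i$ qualifies at just one point. In (a) it is at most $\delta(u,v)$. In (b), the function $g_i-t\rho$ is 3-Lipschitz, so such $t$ satisfy $|g_i(u)-t\rho_u|\le3\delta(u,v)$. □

**Lemma 4.** *Given unit vectors $z_u$ and $0<p\le1/2$, we can sample a partition in expected time $\mathrm{poly}(n,1/p)$ with two properties.*

1. *It separates $u$ and $v$ with probability $O(\sqrt{\ln(1/p)})\,\|z_u-z_v\|$.*
2. *If $\langle z_u,z_v\rangle\le0.9$, it keeps them together with probability at most $p$.*

*Proof.* Let $s=\sqrt{40\ln(1/p)}$, and let $\Psi$ be the Gaussian tail function. Draw independent standard Gaussian vectors, and assign $u$ to the first one, $\mathbf g$, with $\langle\mathbf g,z_u\rangle\ge s$. The outcome for $u,v$ is decided by the first vector that captures either. A given vector does so with probability at least $\Psi(s)=\Omega(e^{-s^2/2}/s)$.

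Let $\vartheta$ be the angle between $z_u$ and $z_v$. Polar coordinates in their plane show that exactly one is captured with probability at most $(\vartheta/\pi)e^{-s^2/2}$. This gives item 1.

If $\langle z_u,z_v\rangle\le0.9$, then both are captured with probability at most $\Psi(2s/\sqrt{3.8})\le e^{-s^2/38}\Psi(s)$. Here we used that $e^{t^2/2}\Psi(t)$ is decreasing. This gives item 2. □

## 3 Few Small Eigenvalues Give Few Centers

**Lemma 5.** *Let $X_u$ be vectors, and let $\varrho_u>0$ satisfy $|\varrho_u-\varrho_v|\le\|X_u-X_v\|$. There are unit vectors $z_u$ with nonnegative inner products such that*
$$\|z_u-z_v\|^2\le\frac{4\|X_u-X_v\|^2}{\varrho_u^2+\varrho_v^2},\qquad\text{and}\qquad\langle z_u,z_v\rangle\le0.9\ \text{ whenever }\|X_u-X_v\|\ge\varrho_u/2.$$

*Proof.* Prescribe
$$\langle z_u,z_v\rangle=\frac{2\varrho_u\varrho_v}{\varrho_u^2+\varrho_v^2+\|X_u-X_v\|^2}=2\int_0^\infty\varrho_ue^{-t\varrho_u^2}\,\varrho_ve^{-t\varrho_v^2}\,e^{-t\|X_u-X_v\|^2}dt.$$
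This matrix has unit diagonal. It is positive semidefinite because the Gaussian kernel is. The first bound follows from $(\varrho_u-\varrho_v)^2\le\|X_u-X_v\|^2$. For the second, $2\varrho_u\varrho_v/(\frac54\varrho_u^2+\varrho_v^2)\le\sqrt{4/5}$. □

**Lemma 6** (Centers). *Let $X_u$, $u\in V$, be vectors, and write $\mathrm{dist}(u,S)=\min_{s\in S}\|X_u-X_s\|$. The following sets can be found in polynomial time.*

*(a) For a measure $m$ on $V$ and $\theta>0$: a set $S$ with $|S|\le1+m(V)/\theta$ such that every $u$ satisfies*
$$m\{v:\|X_u-X_v\|<\mathrm{dist}(u,S)/2\}<\theta.$$

*(b) A set $S$ with $|S|\le4r$ and $\sum_ud_u\,\mathrm{dist}(u,S)^2\le O(\ln(2r)/\lambda)\,\mathcal E(X)$.*

*Proof.* (a) If $m(V)<\theta$, any single point works. Otherwise let $\varrho_u$ be the least radius at which the closed ball about $u$ has measure at least $\theta$. This function is 1-Lipschitz, and the open ball of radius $\varrho_u$ has measure below $\theta$. Scan the vertices by increasing $\varrho_u$, keeping a vertex if its closed ball in $V$ is disjoint from those already kept. At most $m(V)/\theta$ vertices are kept, and $\mathrm{dist}(u,S)\le2\varrho_u$.

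(b) Apply this construction with $m=\tau$ and $\theta=1/4$. Take $z_u$ from Lemma 5 where $\varrho_u>0$. With $t=\lceil10\ln(4r)\rceil$, put $Y_u=\varrho_uz_u^{\otimes t}$ there, and $Y_u=0$ elsewhere. Then
$$\|Y_u-Y_v\|^2=(\varrho_u-\varrho_v)^2+2\varrho_u\varrho_v\big(1-\langle z_u,z_v\rangle^t\big)\le(1+2t)\|X_u-X_v\|^2.$$
Splitting at the open ball about $u$ gives $\sum_v\tau_v\langle z_u,z_v\rangle^t\le\frac14+0.9^tr\le\frac12$. So Lemma 2(b) gives $\|PY\|_d^2\le\frac12\|Y\|_d^2$. By (3), $\sum_ud_u\varrho_u^2\le2(1+2t)\mathcal E(X)/\lambda$. □

The next lemma is the source of the leading term $1/\lambda$.

**Lemma 7** (Blocks). *In polynomial time we can partition $V$ into at most $4r$ blocks $V_i$ and a remainder $R$ with $\mathrm{Vol}(R)\le e^KB$, so that for some $\beta_i\in\{0,1\}$,*
$$\sum_i\mathrm{Vol}\{u\in V_i:x_u\ne\beta_i\}\le(1+11\eta)B/\lambda.$$

*Proof.* Let $\xi=B/\mathrm{Vol}(V)$ and $X_u=(\varphi_i(u)/\sqrt{\lambda_i+\xi})_i$, so that $\mathcal E(X)\le r$. Take the centers from Lemma 6(b). Put $u$ in the group of its nearest center if that center is within $\eta/\sqrt{2B}$. The blocks are the groups of volume greater than $B/(\lambda\eta^2)$, and all other vertices form $R$. By Markov's inequality and $\eta^2\ge\lambda/100$, we have $\mathrm{Vol}(R)=O(r^2/\lambda^2)B\le e^KB$.

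Write $y=Px=\sum_i\hat x_i\varphi_i$. Then $\sum_i(\lambda_i+\xi)\hat x_i^2\le2B$, so $|y_u-y_v|\le\sqrt{2B}\|X_u-X_v\|$. Hence $y$ varies by at most $2\eta$ on a block.

By (3), $\|x-y\|_d^2\le B/\lambda$. So each block $V_i$ contains a vertex $u$ with $|x_u-y_u|\le\eta$, and we set $\beta_i=x_u$. Every $v\in V_i$ with $x_v\ne\beta_i$ has $|x_v-y_v|\ge1-3\eta$. The total volume of such vertices is at most $(1-3\eta)^{-2}B/\lambda\le(1+11\eta)B/\lambda$. □

## 4 Algorithm for Graph Partitioning

### 4.1 The relaxation

We need a finer description of $x$ on $R$. In the following theorem, think of $e^{-J_A}$ as the fraction of the class $A$ that disagrees with the label $b_A$. The left side of (4) is then an entropy.

**Theorem 8** (Classes). *In randomized polynomial time we can partition $R$ into $O(rK)$ classes so that the following holds with probability at least $1/2$. Write $A(v)$ for the class of $v$. There are $b_A\in\{0,1\}$ and $J_A\in\{1,\dots,K\}$ with*
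$$\sum_{v\in R}d_v\Big(J_{A(v)}\,1[x_v\ne b_{A(v)}]+e^{-J_{A(v)}}\Big)\le\Lambda,\qquad\text{where }\Lambda=C_1\frac{K\ln K}{\lambda}B\tag{4}$$
*and $C_1\ge1$ is an absolute constant.*

The proof is in Section 6. The algorithm knows the blocks and the classes, but not $\beta_i$, $b_A$ or $J_A$.

Let $\mathcal I$ be the set of pairs $\gamma=(A,j)$, where $A$ is a class and $0\le j<K$ is an integer. We add *auxiliary points* to $V$: two points $o_0,o_1$, a point $c_i$ for each block, and a point $m_{\gamma,A'}$ for each $\gamma\in\mathcal I$ and each class $A'$.

**Definition 9.** Let $\mathcal K$ be the set of metrics $\delta\le1$ on $V$ and the auxiliary points, of the form $\delta(p,q)=\|X_p-X_q\|^2$, for which there exist numbers $\omega_\gamma\in[0,1]$ and 1-Lipschitz functions $g_\gamma:V\to[0,1]$ satisfying
$$\sum_{\{u,v\}}w_{uv}\delta(u,v)\le B,\qquad\delta(u,o_b)=0\ \text{ for }u\in F_b,\tag{5}$$
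$$\sum_i\sum_{u\in V_i}d_u\,\delta(u,c_i)\le(1+11\eta)B/\lambda,\tag{6}$$
$$\sum_{v\in R}d_v\sum_{j<K}\big(g_{(A(v),j)}(v)+e^{-j}\omega_{(A(v),j)}\big)\le2\Lambda,\tag{7}$$
$$\sum_{v\in R}d_v\big(\delta(v,m_{\gamma,A(v)})-g_\gamma(v)\big)_+\le\Lambda\,\omega_\gamma\quad\text{for all }\gamma\in\mathcal I.\tag{8}$$

The set $\mathcal K$ is convex and is described by a semidefinite program of polynomial size.

**Lemma 10.** *If (4) holds, then $x$ extends to a $0/1$ labeling of the auxiliary points whose cut metric $\delta^*$ lies in $\mathcal K$.*

*Proof.* Label $o_b$ by $b$ and $c_i$ by $\beta_i$. This gives (5) and (6). Now consider $\gamma=(A,j)$.

- If $j<J_A$, set $\omega_\gamma=0$ and $g_\gamma(v)=1[x_v\ne b_A]$, and label every $m_{\gamma,A'}$ by $b_A$. The left side of (8) is zero.
- If $j\ge J_A$, set $\omega_\gamma=1$ and $g_\gamma=0$, and label $m_{\gamma,A'}$ by $b_{A'}$. Then (8) follows from (4), because every $J_{A'}\ge1$.

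The inner sum in (7) is at most $J_{A(v)}1[x_v\ne b_{A(v)}]+2e^{-J_{A(v)}}$, so (7) also follows from (4). □

### 4.2 Main theorem on rounding

The relaxation has no size constraint. The size is enforced by the rounding.

**Theorem 11** (Rounding). *Suppose (4) holds. Given $\delta\in\mathcal K$, we can sample in expected polynomial time an admissible set $U$ and an explicit linear functional $\Phi$ on metrics. The coefficients of $\Phi$ are nonnegative and sum to at most $n^{O(1)}B$. Moreover:*

1. *$\Gamma(U)\le\Phi(\delta^*)+B$ always.*
2. *$\mathbb E\,\Phi(\delta)\le\alpha B$, where $\alpha=1/\lambda+O\big(K+\sqrt{K\ln(K/\lambda)/\lambda}\big)$.*

*Proof of Theorem 1.* Suppose (4) holds. We use projected gradient steps, as in [Zin03]. Start from any $\delta\in\mathcal K$, and repeat the following round.

Sample from Theorem 11 until $\Phi(\delta)\le(\alpha+1)B$. By Markov's inequality, this takes at most $\alpha+1$ trials in expectation. Record $U$. Write $\Phi=\langle c,\cdot\rangle$, and stop if $c=0$. Otherwise replace $\delta$ by the Euclidean projection of $\delta+Bc/\|c\|^2$ onto $\mathcal K$.

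If $\Phi(\delta^*)>(\alpha+2)B$ in some round, then $\langle c,\delta^*-\delta\rangle>B$. Since $\delta^*\in\mathcal K$, the update decreases $\|\delta-\delta^*\|^2$ by at least $B^2/\|c\|^2\ge n^{-O(1)}$. This squared distance starts at $n^{O(1)}$ or less. So within polynomially many rounds we have $\Phi(\delta^*)\le(\alpha+2)B$, and the recorded set satisfies
$$\Gamma(U)\le(\alpha+3)B\le(\alpha+3)(1+\lambda)\mathrm{OPT}.$$
This is (1). Independent repetition raises the success probability. □

## 5 The Rounding Algorithm and Its Analysis

This section proves Theorem 11. Fix $\delta\in\mathcal K$, together with its vectors $X$ and its witnesses $g,\omega$.

### 5.1 Building the tree

Put $\theta=\lambda B/K$. Let the set $S$ of *centers* consist of the auxiliary points, the set from Lemma 6(b), and the set from Lemma 6(a) for the measure $\mathrm{Vol}(\cdot\cap R)$ and the threshold $\theta$. Both $|S|$ and $|\mathcal I|$ are at most $e^{O(K)}$.

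Put $\rho_u=\min_{s\in S}\delta(u,s)$. By Lemma 6, (5) and (6),
$$\sum_ud_u\rho_u=O(KB/\lambda),\qquad\sum_{u\notin R}d_u\rho_u\le(1+11\eta)B/\lambda,\tag{9}$$
$$\mathrm{Vol}\{v\in R:\delta(u,v)<\rho_u/4\}<\theta\quad\text{for every }u.\tag{10}$$
The function $\rho$ is 1-Lipschitz for $\delta$, and $\sqrt\rho$ is 1-Lipschitz for the Euclidean distance. On the vertices with $\rho_u>0$, take $z_u$ from Lemma 5 with $\varrho=\sqrt\rho$.

**Algorithm 1.** All random choices are independent, and "first" refers to uniformly random orders of $S$ and $\mathcal I$.

1. *Levels.* Draw $y$ uniformly from $[0,1]$. Put $t_i=2^{y-i}$ for $0\le i\le L$, where $t_L$ is below every positive distance. Let $\pi_i(u)$ be the first center within distance $t_i$ of $u$, or $\bot$ if there is none.
2. *A nearly closest center.* Draw $t$ uniformly from $[1,1+\eta]$. Let $\pi(u)$ be the first center within distance $t\rho_u$ of $u$.
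3. *A small set containing $u$.* Draw $t'\in[\frac18,\frac14]$ and $t''\in[\frac14,\frac12]$ uniformly. Put $h_{\gamma,j}(u)=\max\{g_\gamma(u),e^{-j}\omega_\gamma\}$. For $\rho_u>0$, let $j(u)$ be the least $j\in\{0,\dots,K-1\}$ with $\min_\gamma h_{\gamma,j}(u)\le t'\rho_u$. Let $\gamma(u)$ be the first $\gamma$ with $h_{\gamma,j(u)}(u)\le t''\rho_u$. If there is no such $j$, put $j(u)=K$ and $\gamma(u)=\bot$.
4. *Gaussian refinement.* For each $0\le j\le K$, draw a partition $\mathcal G_j$ from Lemma 4 with parameter $p_j=\theta e^{-j}/\Lambda$. The *tag* of $u$ consists of $j(u)$, $\gamma(u)$, and the cell of $u$ in $\mathcal G_{j(u)}$. Vertices with $\rho_u=0$ share an empty tag.

Give $u$ the word
$$\big(\pi_0(u),\ \dots,\ \pi_L(u),\ (\pi(u),\mathrm{tag}(u)),\ u\big).$$
The first letter is the same for all $u$, so the nonempty prefixes form a rooted tree whose leaves are the vertices. We write $C$ both for a node and for the set of leaves below it, and $C^+$ for its parent. The parents of leaves are called *pieces*.

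Each internal node $C$ has a center $s_C$. For a piece, it is the common value of $\pi$. For any other internal node, it is the last letter different from $\bot$. Merge a node other than a piece with its parent if they have the same set and the same center. This leaves polynomially many nodes.

We have $\pi_i(u)=\bot$ exactly when $t_i<\rho_u$. So on each piece, either $\rho$ vanishes, or it is positive and varies by a factor of at most $2$. Call a piece *light* if $\rho>0$ on it and its volume is at most $B$. Define
$$\Phi(\delta')=\sum_{C\text{ internal, not the root}}\Gamma(C)\,\delta'(s_C,s_{C^+})+\sum_{C\text{ light}}\Gamma(C)\sum_{u\in C}\frac{a_u}{a(C)}\,\delta'(u,s_C)+\sum_{u\text{ in no light piece}}d_u\,\delta'(u,\pi(u)),\tag{11}$$
with the convention $0/0=0$. By (2), the coefficients sum to at most $n^{O(1)}B$.

### 5.2 Meeting the size constraint

The *cost* of a $0/1$ labeling of the tree is the sum of $\Gamma(C)$ over the nodes labeled differently from their parents. Let $U$ be the set of leaves labeled $1$. Every edge cut by $U$ leaves one of these nodes, so $\Gamma(U)$ is at most the cost.

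A dynamic program over triples (node, label, size) finds a cheapest labeling for which $U$ is admissible. We output this $U$. The next claim proves item 1 of Theorem 11.

**Claim 12.** *Some labeling with admissible $U$ costs at most $\Phi(\delta^*)+B$.*

*Proof.* Label each internal node $C$ by $x_{s_C}$. Label each leaf $u$ outside the light pieces by $x_u$. The cost so far is at most the first and third sums of (11) at $\delta^*$. Vertices of $F_0\cup F_1$ have $\rho=0$, so they receive the right labels.

For a light piece $C$, let $f_C$ be the fraction of its size on which $x$ differs from $x_{s_C}$. The second sum of (11) is $\sum_C\Gamma(C)f_C$. The condition that the total size equal $\mu$ is one linear equation in the $f_C$. Minimize $\sum_C\Gamma(C)f'_C$ over $f'_C\in[0,1]$, subject to that equation. An optimal vertex has at most one fractional coordinate.

If $f'_C=0$, give all leaves of $C$ the label of $C$. If $f'_C=1$, flip the label of $C$ and give its leaves the new label. This adds at most $\Gamma(C)$ to the cost.

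In the fractional piece, label leaves $1$ one at a time, stopping before the total size would exceed $\mu$. Label the others $0$. This adds at most $\mathrm{Vol}(C)\le B$. By (2), these leaves are original vertices, so the total size ends in $(\mu-a_{\max},\mu]$. □

### 5.3 Bounding the expected cost

We now prove item 2 of Theorem 11.

**The third sum of (11).** We first show that if $\rho_u>0$, then the piece $C(u)$ containing $u$ satisfies
$$\mathbb E\,\mathrm{Vol}(C(u)\cap R)\le2\theta.\tag{12}$$
Condition on step 3, and let $j=j(u)$ and $\gamma=\gamma(u)$. Let $W$ be the set of $v\in R$ with $\rho_v>0$ that have the same pair $(j,\gamma)$.

If $j<K$, then every $v\in W$ satisfies
$$\delta(v,m_{\gamma,A(v)})-g_\gamma(v)\ \ge\ \rho_v/2\ \ge\ e^{-j}\omega_\gamma .$$
By (8), $W$ is empty when $\omega_\gamma=0$, and otherwise $\mathrm{Vol}(W)\le\Lambda e^j$. If $j=K$, the same bound follows from $\mathrm{Vol}(R)\le e^KB$.

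By Lemmas 5 and 4, a vertex $v\in W$ with $\delta(u,v)\ge\rho_u/4$ shares the cell of $u$ with probability at most $p_j$. Such vertices contribute at most $\theta$ to the expectation. The others contribute at most $\theta$ by (10). This proves (12).

A piece $C$ that is not light, and on which $\rho>0$, has volume greater than $B$. Since $\rho$ varies by a factor of at most $2$ on it,
$$\sum_{v\in C\cap R}d_v\rho_v\le\frac{2\,\mathrm{Vol}(C\cap R)}B\sum_{u\in C}d_u\rho_u.$$
By (12) and (9), the total over such pieces has expectation at most $(4\theta/B)\cdot O(KB/\lambda)=O(B)$. We also have $\delta(u,\pi(u))\le(1+\eta)\rho_u$. Using (9) for the vertices outside $R$, the third sum therefore has expectation at most
$$(1+O(\eta))B/\lambda+O(B).\tag{13}$$

**The first two sums of (11).** Expand each $\Gamma(C)$ into edges. The edge $uv$ is charged, per unit weight, by the nodes that contain exactly one of $u,v$.

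A node at level $i$ charges at most $t_{i-1}+t_i=3t_i$. The piece containing $u$ charges at most $(1+\eta)\rho_u+2\rho_u$ in the first sum, and at most $2(1+\eta)\rho_u$ in the second. If $u$ and $v$ are first separated at level $i$, then $\rho_u,\rho_v\le2t_i$. So if $\rho_u\ge\rho_v$, the total charge is at most
$$O(1)\sum_it_i\,1[\pi_i(u)\ne\pi_i(v)]\ +\ O(\rho_u)\cdot1[\pi(u)\ne\pi(v)\text{ or }\mathrm{tag}(u)\ne\mathrm{tag}(v)].$$

For any function $\chi\ge0$ we have $\mathbb E\sum_it_i\chi(t_i)\le\frac1{\ln2}\int_0^\infty\chi$. By Lemma 3(a), the first term therefore has expectation $O(K)\delta(u,v)$.

If $\rho_v=0$, then $\rho_u\le\delta(u,v)$, and the second term is $O(\delta(u,v))$. Otherwise Lemma 3(b) gives the following bounds.

- The centers $\pi(u)$ and $\pi(v)$ differ with probability $O(K/\eta)\,\delta(u,v)/\rho_u$.
- The indices $j(u)$ and $j(v)$ differ with probability $O(K)\,\delta(u,v)/\rho_u$. Here we apply the lemma with $N=1$ to each of the $K$ functions $\min_\gamma h_{\gamma,j}$.
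- Given a value of $t'$ for which $j(u)=j(v)$, we have $\gamma(u)\ne\gamma(v)$ with probability $O(K)\,\delta(u,v)/\rho_u$.

Finally, given $j(u)=j(v)=j$, Lemmas 4 and 5 show that the cells differ with probability $O\big(\sqrt{\ln(1/p_j)\,\delta(u,v)/\rho_u}\big)$.

Sum over the edges, using (5) and Cauchy–Schwarz. The first two sums have expectation at most
$$O(KB/\eta)+O\Big(B\cdot\mathbb E\sum_{u:\,\rho_u>0}d_u\rho_u\ln(1/p_{j(u)})\Big)^{1/2}.\tag{14}$$

Here $\ln(1/p_j)=j+O(\ln(K/\lambda))$. For $v\in R$ and each $j<j(v)$, the definition of $j(v)$ gives $h_{(A(v),j),j}(v)>\rho_v/8$. So (7) yields $\sum_{v\in R}d_v\rho_vj(v)\le16\Lambda$. Outside $R$ we use $j(u)\le K$. With (9), the sum inside (14) is $O(BK\ln(K/\lambda)/\lambda)$.

By the choice of $\eta$, both $\eta/\lambda$ and $K/\eta$ are $O(K+\sqrt{K/\lambda})$. Adding (13) and (14) completes the proof of Theorem 11. □

## 6 Choosing Good Classes

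It remains to prove Theorem 8. We cover the graph fractionally by parts in which a set of relative measure $e^{-J}$ has expansion $\Omega(J\lambda/(K\ln K))$, for $\ln 2\le J\le K$. We then sample a few of these parts. Set
$$\sigma=\lambda/100,\qquad T=16K/\sigma,\qquad\zeta=B/n^2.$$

A *part* is a nonzero function $\psi\ge0$ on $V$ with $\Delta\psi\le\sigma\psi$ at every vertex. It carries the measure $\nu_u=d_u\psi_u^2$, and we write $\|f\|_\nu=\|\psi f\|_d$. For functions on the support of $\psi$, define
$$\mathcal D_\psi(f)=\sum_{\{u,v\}}w_{uv}\psi_u\psi_v\|f_u-f_v\|^2,\qquad\mathcal E_\psi(f)=\mathcal D_\psi(f)+\zeta\sum_u\|f_u\|^2.$$
The term with $\zeta$ serves only to bound the running time. Expanding squares gives
$$\mathcal E(\psi f)=\mathcal D_\psi(f)+\sum_ud_u\psi_u(\Delta\psi)_u\|f_u\|^2\ \le\ \mathcal D_\psi(f)+\sigma\|f\|_\nu^2.\tag{15}$$

For a subset $S$ of the support, put $J(S)=\min\{K,\ln(\nu(V)/\nu(S))\}$, with $J(\emptyset)=K$. A *splitter* is a nonzero function $f\ge0$ whose support $S$ satisfies
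$$\nu(S)\le\nu(V)/2\qquad\text{and}\qquad\mathcal E_\psi(f)\le\frac{J(S)}T\|f\|_\nu^2.$$

### 6.1 Finding a splitter

**Lemma 13.** *There is a polynomial-time algorithm that searches for a splitter of a given part $\psi$. If it finds none, then every $S\subseteq\operatorname{supp}\psi$ with $\nu(S)\le\nu(V)/2$ satisfies*
$$J(S)\,\nu(S)\le200\,T\ln K\cdot\big(\mathcal D_\psi(1_S)+\zeta n\big).\tag{16}$$

*Proof.* Rescale $\psi^2$ and $\zeta$ by a common factor so that $\nu(V)=1$. Let $\Delta_\psi$ be the self-adjoint operator on $L^2(\nu)$ with quadratic form $\mathcal E_\psi$. Its off-diagonal entries are nonpositive.

Suppose that $s\ge0$, that $f=(h-s)_+$, and that $\Delta_\psi h\le\phi h$ on the support of $f$. Since $(f_u-f_v)^2\le(f_u-f_v)(h_u-h_v)$ and $f^2\le fh$,
$$\mathcal E_\psi(f)\le\langle f,\Delta_\psi h\rangle_\nu\le\phi\|f\|_\nu^2+\phi s\sum_u\nu_uf_u.\tag{17}$$

Let $S$ violate (16). We describe polynomially many candidate functions, computable without knowing $S$, and show that one of them is a splitter.

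**The case $J(S)<24$.** Testing on the span of $1_S$ and $1-1_S$ shows that the second eigenvalue of $\Delta_\psi$ is at most $48/(200T)<(\ln2)/T$. Consider the positive and negative parts of the first two eigenfunctions. Two of the nonzero ones have disjoint supports, either because an eigenfunction changes sign or by orthogonality. One of these two has support of measure at most $1/2$. It is a splitter, by (17) with $s=0$.

**The case $J(S)\ge24$.** The algorithm tries every integer $j\in[24,K]$. Consider $j=\lfloor J(S)\rfloor$, and put $\phi=j/(100T\ln K)$. Find a positive semidefinite matrix $H$ with nonnegative entries such that
$$\sum_u\nu_uH_{uu}=1,\qquad\sum_{u,v}\nu_u\nu_vH_{uv}\le e^{-j},\qquad\Delta_\psi h\le\phi h\ \text{ for every column }h\text{ of }H.$$

This program is feasible. Let $\xi\ge0$ minimize $\mathcal E_\psi$ among unit-norm functions supported in $S$. The minimum is at most $\mathcal E_\psi(1_S)/\nu(S)\le\phi$. So $\Delta_\psi\xi\le\phi\xi$ on $S$, and $\Delta_\psi\xi\le0$ off $S$. Also $(\sum_u\nu_u\xi_u)^2\le\nu(S)\le e^{-j}$. Thus $\xi\xi^{\mathsf T}$ is a solution.

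Write $H_{uv}=\langle X_u,X_v\rangle$, so that $\mathcal E_\psi(X)\le\phi$. Let $m_u=\nu_uH_{uu}$, which is a probability measure. Assume, for a contradiction, that none of the candidates below is a splitter.

*Step 1: most vertices are regular.* Call $v$ *regular* if
$$0<H_{vv}\le4e^K\qquad\text{and}\qquad\sum_u\nu_uH_{uv}\le100e^{-j}H_{vv}.$$
The candidate $f_u=(\|X_u\|-e^{K/2})_+$ has $\mathcal E_\psi(f)\le\phi$, and its support has $\nu$-measure at most $e^{-K}$. As it is not a splitter, $\|f\|_\nu^2\le\phi T/K\le0.01$. Hence $m\{u:H_{uu}>4e^K\}\le0.04$. By Markov's inequality, the second condition fails on $m$-measure at most $0.01$. So the irregular vertices have $m$-measure below $1/16$.

*Step 2: some column is large on a noticeable set.* Let $\bar X_u=X_u/\|X_u\|$ and $t=\lfloor\sigma/\phi\rfloor\ge800K/j$. Put $Y_u=\|X_u\|\bar X_u^{\otimes t}$, with $Y_u=0$ if $X_u=0$. Then $\|\psi Y\|_d=1$ and $\mathcal D_\psi(Y)\le t\,\mathcal D_\psi(X)\le\sigma$.

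By (15) and (3), $\|\psi Y-P(\psi Y)\|_d^2\le1/50$. So the restriction $Y'$ of $Y$ to the regular vertices has $\|P(\psi Y')\|_d\ge1-\frac17-\frac14>\frac12$. Lemma 2(c) gives
$$\sum_{u,v\text{ regular}}m_um_v\langle\bar X_u,\bar X_v\rangle^{2t}\ge\frac1{16r}.$$
Pairs with $\langle\bar X_u,\bar X_v\rangle\le e^{-j/4}$ contribute at most $e^{-jt/2}\le1/(32r)$. The other pairs thus have $(m\times m)$-measure at least $1/(32r)$. By symmetry, at least half of this measure has $H_{uu}\ge H_{vv}$.

By averaging, there is a regular $v$ such that $h_u=H_{uv}/H_{vv}$ exceeds $e^{-j/4}$ on a set of regular vertices of $m$-measure at least $1/(64r)$. For this $h$,
$$\Delta_\psi h\le\phi h,\qquad\sum_u\nu_uh_u\le100e^{-j},\qquad\nu\{h>e^{-j/4}\}\ge\frac{e^{-K}}{256r}>e^{-2K}.\tag{18}$$

*Step 3: the level sets of $h$ shrink too fast.* Put $i_0=\lceil j/4\rceil$ and $s_{i_0}=e^{-j/2}$. For $i_0\le i<2K$, put $s_{i+1}=s_i(1+8\phi T/i)$. The remaining candidates are the functions $(h-s_i)_+$. We show by induction that
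$$\nu\{h>s_i\}\le e^{-i}\qquad(i_0\le i\le2K).$$
For $i=i_0$ this follows from Markov's inequality, since $j\ge24$.

Suppose it holds for some $i<2K$, and let $f=(h-s_i)_+$, which we may assume is nonzero. Its support has $J\ge i/2$. Since $f$ is not a splitter, (17) and Cauchy–Schwarz give
$$\frac i{2T}\|f\|_\nu^2\le\phi\|f\|_\nu^2+\phi s_ie^{-i/2}\|f\|_\nu.$$
As $\phi T\le i/4$, we get $\|f\|_\nu\le(4\phi T/i)s_ie^{-i/2}=\frac12(s_{i+1}-s_i)e^{-i/2}$. Chebyshev's inequality gives $\nu\{h>s_{i+1}\}\le e^{-i}/4$, which completes the induction.

Finally, $s_{2K}\le e^{-j/2}\exp(8\phi T\ln(2K))\le e^{-j/4}$. This contradicts (18). □

### 6.2 A fractional decomposition

**Lemma 14.** *In polynomial time we can find at most $n$ parts $\psi_i$, each satisfying (16), such that $\sum_i\psi_i^2\le1$ pointwise and*
$$\mathrm{Vol}(W)\le2\sum_i\|\psi_i1_W\|_d^2+\frac4\sigma\big(\Gamma(W)+B\big)\qquad\text{for all }W\subseteq V.\tag{19}$$

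*Proof.* For any function $\psi\ge0$, define
$$\ell(\psi)=\min\Big\{\sum_ud_u\psi_u^2\,l_u:\ l\in[0,\infty]^V,\ \sum_u\tau_ue^{-l_u}\le\tfrac1{16}\Big\},\qquad\mathcal F(\psi)=\mathcal E(\psi)-\sigma\|\psi\|_d^2+\frac\sigma{2K}\ell(\psi),$$
with the convention $0\cdot\infty=0$. The quantity $\ell$ is monotone in $\psi$. Taking $l\equiv K$ shows that $\ell(\psi)\le K\|\psi\|_d^2$.

Starting from the empty family, we maintain a family with $\sum_i\psi_i^2\le1$ and decrease the potential $\sum_i\mathcal F(\psi_i)$. The potential is always at least $-\sigma\mathrm{Vol}(V)\ge-n^3B$. There are two moves, each followed by a cleanup.

*Cleanup.* Replace each function $\psi$ by a minimizer of $\mathcal E(\psi')-\sigma\|\psi'\|_d^2$ over $0\le\psi'\le\psi$. This problem is convex in the variables $(\psi'_u)^2$. Where $\psi'_u>0$, the first-order condition gives $(\Delta\psi')_u\le\sigma\psi'_u$. Where $\psi'_u=0$, that inequality is automatic. So after discarding zero functions, all members are parts.

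Next replace $\psi_i$ by $\sqrt{y_i}\,\psi_i$, where $y$ is an optimal vertex of
$$\min\Big\{\sum_iy_i\mathcal F(\psi_i):\ y\ge0,\ \sum_iy_i\psi_i^2\le1\Big\}.$$
At most $n$ parts survive. Neither step increases the potential, since $\ell$ is monotone and $\mathcal F$ is homogeneous of degree two.

*Insertion.* For a set $W$, make all parts zero on $W$ and add the function $1_W$. Every edge leaving $W$ then contributes at most twice its weight to $\sum_i\mathcal E(\psi_i)$, and no other edge contributes more than before. So the potential changes by at most
$$2\Gamma(W)-\frac\sigma2\mathrm{Vol}(W)+\sigma\sum_i\|\psi_i1_W\|_d^2.$$
Minimizing this over $W$ is a minimum cut problem. We make the move if the minimum is at most $-\zeta$. If it is not, then (19) holds.

*Splitting.* Suppose Lemma 13 finds a splitter $f$ for a part $\psi$. Let $S$ be its support and $J=J(S)$. Scale $f$ so that $\max f^2=1/2$, and replace $\psi$ by $\psi\sqrt{1-f^2}$ and $\psi f$. The map $y\mapsto\sqrt{1-y^2}$ is 1-Lipschitz on $[0,1/\sqrt2]$. So by the identity in (15), $\sum_i\mathcal E(\psi_i)$ grows by at most $2\mathcal E_\psi(f)$.

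We claim that $\sum_i\ell(\psi_i)$ falls by at least $\frac38J\|f\|_\nu^2$. By (15), both $\psi$ and $\psi f$ have $\mathcal E(\cdot)/\|\cdot\|_d^2\le\sigma+K/T\le\lambda/16$. By Lemma 2(a), each has at most a quarter of its squared norm on any set $Q$ with $\tau(Q)\le1/16$. This applies to the zero set of any feasible $l$.

By Lagrange multipliers, an optimal $l$ for $\psi$ satisfies $\tau_ue^{-l_u}=\min\{\tau_u,c\,\nu_u\}$ for some $c>0$. Summing over the vertices with $l_u>0$ gives $\frac34c\,\nu(V)\le\frac1{16}$. Since $J\ge\ln2$,
$$\sum_{u\in S}\tau_ue^{-l_u}\le c\,\nu(S)\le\tfrac1{16}\cdot\tfrac43e^{-J}\le\tfrac1{16}e^{-J/2}.$$
Hence the vector $l'$ that equals $(l-J/2)_+$ on $S$ and $\infty$ elsewhere is feasible. Use $l'$ for $\psi f$, and keep $l$ for the other function. On $S$ we have $l'\le l$, and $l'=l-J/2$ wherever $l'>0$. These vertices carry at least three quarters of $\|f\|_\nu^2$, which proves the claim.

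By the definition of a splitter and the choice of $T$, the potential changes by at most
$$2\mathcal E_\psi(f)-\frac{3\sigma}{16K}J\|f\|_\nu^2\ \le\ -\mathcal E_\psi(f)\ \le\ -\zeta/2.$$

So after $O(n^5)$ moves neither move applies, and the family is as required. □

### 6.3 From parts to classes

*Proof of Theorem 8.* Take the parts $\psi_i$ of Lemma 14, with measures $\nu_i$. Since $\sum_i\psi_i(u)\psi_i(v)\le1$,
$$\sum_i\mathcal D_{\psi_i}(1_W)\le\Gamma(W)\qquad\text{for all }W.\tag{20}$$

*Well-covered vertices.* Put $q_i=\sum_u\tau_u\psi_i(u)^2$, so that $\sum_iq_i\le r$. The set $Q_i=\{u:\psi_i(u)^2>16q_i\}$ has $\tau(Q_i)\le1/16$. By Lemma 2(a) and (15),
$$\|\psi_i1_{W\cap Q_i}\|_d^2\le\tfrac14\|\psi_i1_W\|_d^2+\tfrac2\lambda\mathcal D_{\psi_i}(1_W).$$
Let $c(u)=\sum_{i:\,u\notin Q_i}\psi_i(u)^2\le1$. Summing over $i$ and using (19) and (20), we get
$$\mathrm{Vol}(W)\le\tfrac83\sum_{u\in W}d_uc(u)+O\big((\Gamma(W)+B)/\lambda\big).$$
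Put $Z=\{u:c(u)\ge1/6\}$. The sum on the right is at most $\mathrm{Vol}(W\cap Z)+\mathrm{Vol}(W)/6$. So for an absolute constant $C$,
$$\mathrm{Vol}(W)\le5\,\mathrm{Vol}(W\cap Z)+\frac C\lambda\big(\Gamma(W)+B\big)\qquad\text{for all }W.\tag{21}$$

*Routing to $Z$.* Give each vertex $v$ supply $d_v$, each edge capacity $Cw_{uv}/\lambda$, and each $z\in Z$ sink capacity $5d_z$. By (21) and the max-flow min-cut theorem, all but $CB/\lambda$ of the supply can be routed.

Decompose such a flow into paths. For each $v$, follow a random unit of its supply, and let $z(v)$ be its endpoint if it is routed. The expected volume of the vertices with $z(v)=z$ is at most $5d_z$. The expected volume of the vertices that are unrouted or have $x_{z(v)}\ne x_v$ is at most $2CB/\lambda$.

*Sampling parts.* We use correlated sampling, as in [KT02]. Make $96rK$ independent trials, each of which offers part $i$ with probability $q_i/r$ and otherwise offers nothing. A vertex $z\in Z\setminus Q_i$ accepts an offer of part $i$ with probability $\psi_i(z)^2/(16q_i)$.

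Each $z\in Z$ accepts in a given trial with probability $c(z)/(16r)\ge1/(96r)$. So it never accepts with probability at most $e^{-K}$. Its first accepted part is $i$ with probability at most $6\psi_i(z)^2$.

The class of $v\in R$ is the first part accepted by $z(v)$. If this is undefined, $v$ goes to a spare class. There are $O(rK)$ classes, and
$$\sum_{v\in R}d_v\Pr[z(v)=z\text{ and }A(v)=i]\le30\,\nu_i(z).\tag{22}$$

*The entropy bound.* Let $b_i$ be a majority value of $x$ under $\nu_i$. Let $S_i=\{u\in\operatorname{supp}\psi_i:x_u\ne b_i\}$ and $J_i=\lceil J(S_i)\rceil\le2J(S_i)$. For the spare class take $b=0$ and $J=K$. By (16), (20) and $\zeta n^2=B$,
$$\sum_iJ_i\,\nu_i(S_i)\le800\,T\ln K\cdot B=O\Big(\frac{K\ln K}\lambda B\Big).\tag{23}$$

Consider the first term of (4). The vertices of $R$ that are spare or have $x_{z(v)}\ne x_v$ have expected volume at most $2CB/\lambda+e^{-K}\mathrm{Vol}(R)$. They contribute $O(KB/\lambda)$. By (22), the other vertices contribute at most $30\sum_iJ_i\nu_i(S_i)$ in expectation.

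In the second term, the classes with $J=K$ contribute at most $e^{-K}\mathrm{Vol}(R)\le B$. Every other class has $e^{-J_i}\le\nu_i(S_i)/\nu_i(V)$. By (22), these contribute at most $30\sum_i\nu_i(S_i)$ in expectation.

Now (23) and Markov's inequality give (4) with probability at least $1/2$. □

## 7 Partitions into $k$ Parts

**Corollary 15.** *Fix $k$, and assume the spectral hypothesis of Theorem 1. In randomized polynomial time, we can find a partition into sets of prescribed cardinalities $\mu_1,\dots,\mu_k$ whose cut weight is within the ratio (1) of the optimum. The implied constant and the polynomial may depend on $k$.*

*Proof.* Encode the labels as $e_1/\sqrt2,\dots,e_k/\sqrt2$, so that distinct labels are at distance $1$. The proof of Lemma 7 holds with Euclidean norms in place of absolute values. Lemma 10 and Section 5.3 are unchanged.

In Theorem 8, let $b_i$ be a plurality label, and put $J_i=\max\{1,\lceil J(S_i)\rceil\}$. Each other label occupies a set $S'\subseteq S_i$ with $\nu_i(S')\le\nu_i(V)/2$ and $J_i\le2J(S')$. Applying (16) to each such set gives (23) up to a factor $O(k)$.

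In Claim 12, each light piece carries a distribution over labels, subject to $k-1$ size equations. Its cost is $\Gamma(C)$ times the probability of a label other than $x_{s_C}$. An optimal vertex has at most $k-1$ fractional pieces. Their leaves can be labeled to meet all the cardinalities, at a cost of at most $(k-1)B$. The dynamic programs now track $k$ sizes and take time $n^{O(k)}$. □

## References

- [ABS10] S. Arora, B. Barak, D. Steurer. Subexponential algorithms for Unique Games and related problems. FOCS 2010.
- [AHRS25] P. Anderson, S. B. Hopkins, A. Rajaraman, D. Steurer. Faster MAX-CUT on bounded threshold rank graphs. arXiv:2511.11499.
- [AKK+08] S. Arora, S. Khot, A. Kolla, D. Steurer, M. Tulsiani, N. Vishnoi. Unique games on expanding constraint graphs are easy. STOC 2008.
- [BRS11] B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS 2011.
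- [Che24] S.-W. Chen. A fuzzy decomposition method to establish functional inequalities. arXiv:2410.17301.
- [CKR04] G. Călinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SIAM J. Comput., 2004.
- [CMM06] E. Chlamtac, K. Makarychev, Y. Makarychev. How to play unique games using embeddings. FOCS 2006.
- [EGK+14] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen, K. Talwar. Vertex sparsifiers: new results from old techniques. SIAM J. Comput., 2014.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. JCSS, 2004.
- [GMR+11] V. Guruswami, Y. Makarychev, P. Raghavendra, D. Steurer, Y. Zhou. Finding almost-perfect graph bisections. ICS 2011.
- [GS11] V. Guruswami, A. K. Sinop. Lasserre hierarchy, higher eigenvalues, and approximation schemes for quadratic integer programming with PSD objectives. arXiv:1104.4746.
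- [GS12] V. Guruswami, A. K. Sinop. Faster SDP hierarchy solvers for local rounding algorithms. arXiv:1207.4372.
- [KLL+13] T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, L. Trevisan. Improved Cheeger's inequality. arXiv:1301.5584.
- [KT02] J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. J. ACM, 2002.
- [KVV04] R. Kannan, S. Vempala, A. Vetta. On clusterings: good, bad and spectral. J. ACM, 2004.
- [OT13] S. Oveis Gharan, L. Trevisan. Improved ARV rounding in small-set expanders and graphs of bounded threshold rank. arXiv:1304.2060.
- [Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [RS10] P. Raghavendra, D. Steurer. Graph expansion and the Unique Games Conjecture. STOC 2010.
- [RST10] P. Raghavendra, D. Steurer, P. Tetali. Approximations for the isoperimetric and spectral profile of graphs and related parameters. STOC 2010.
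- [Zin03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
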